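\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}

\title{Diffusive bounds at fixed density and abnormal planar diffusion\\ for the random wind-tree model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the random Lorentz gas with cubic scatterers of size $r$, known as the wind-tree model, diffusive behaviour has been established in a low-density limit and for times below $r^{-2}$. We prove the diffusive bound $\EE\max_{s\le t}|X(s)|^2\le Ct$ for all times, at every fixed density and in every dimension $d\ge2$. The constant is uniform in the Boltzmann--Grad scaling. In the plane we show that diffusion is not normal at any density: the central limit theorem and a return probability of order $1/t$ cannot both hold, so the local limit theorem fails. This is a weak form of the abnormal diffusion predicted by Hauge and Cohen in 1969. The proofs split the trajectory at its highest point and need no classification of recollisions.
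\end{abstract}

\section{Introduction}

It is one of the oldest questions of kinetic theory whether a particle that moves deterministically among randomly placed obstacles spreads diffusively. The known answers concern a limit of vanishing density and a restricted range of times. In this paper we obtain results at fixed density and for all times when the obstacles are boxes.

We consider the wind-tree model of P.\ and T.\ Ehrenfest \cite{Ehr} with overlapping trees. Let $d\ge2$ and $\cT=[0,r_1]\times\dots\times[0,r_d]$. The \emph{trees} are the translates of $\cT$ by the points of a Poisson process $\omega$ of intensity $\rho$ in $\R^d$. A point particle $X(t)$ starts at the origin with a velocity chosen uniformly from $\{-1,1\}^d$ and is reflected elastically by the trees. If the origin is covered, then $X\equiv0$. After a diagonal change of coordinates this includes cubic trees with any initial velocity that has no zero component, which is the setting of \cite{LT21}. The frequency of collisions with faces normal to the $i$-th axis is $\nu_i=\rho\prod_{j\ne i}r_j$. Throughout, $\kappa\ge1$ is a number with
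\begin{equation}\label{eq:kappa}
\kappa^{-1}\le\nu_i\le\kappa,\qquad r_i\le\kappa\qquad(1\le i\le d).
\end{equation}
Such a $\kappa$ exists for every choice of parameters. It can be kept fixed in the Boltzmann--Grad limit, in which $r=\max_ir_i\to0$ and the $\nu_i$ stay constant. In that limit $X$ converges on bounded time intervals to a Markovian flight process \cite{Gal69,LT21}.

Lutsko and T\'oth coupled the mechanical trajectory to the flight process in $d=3$, for balls in \cite{LT20} and for cubes in \cite{LT21}. They proved that
\begin{equation}\label{eq:scaling}
t\mapsto T^{-1/2}X(Tt)
\end{equation}
converges to Brownian motion when $r\to0$ and $T\to\infty$ together, provided $T$ stays somewhat below $r^{-2}$. Matthies and Winter \cite{MW} extended the range for balls to $T=o(r^{-2}|\log r|^{-1})$ and showed that this coupling can go no further. As both \cite{LT20} and \cite{MW} point out, recollisions of every length appear at $T\sim r^{-2}$, so a different method is needed there. The problem behind these works is the behaviour of \eqref{eq:scaling} as $T\to\infty$ with $r$ and $\rho$ fixed. For the wind-tree model we know of no earlier bound in this regime, not even $\EE|X(t)|^2=O(t^{2-\varepsilon})$.

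Our first result, Theorem~\ref{thm:main}, is that
\[
\EE\max_{s\le t}|X(s)|^2\le C(d,\kappa)\,t\qquad\text{for all }t\ge0 .
\]
Thus \eqref{eq:scaling} stays bounded in mean square at fixed density. The same is true in the joint limit, with no condition on $T(r)$. By the convergence to the flight process, no bound that is uniform in $r$ can have a smaller order in $t$. We also prove the upper bound in Fick's law: the flux through a slab of thickness $R$ is at most $C/R$ (Corollary~\ref{cor:flux}).

Our second result concerns the plane. Two overlapping trees form a concave corner, which sends the particle back along a path parallel to its past. From a formal density expansion, Hauge and Cohen \cite{HC} predicted that this retracing destroys normal diffusion at every positive density. Let $\cU$ be the event that the origin lies in an unbounded component of the vacant set. In Theorem~\ref{thm:plane} we show that whenever $\PP(\cU)>0$,
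\[
\limsup_{t\to\infty}\ t\,\sup_{x\in\R^2}\PP\bigl(|X(t)-x|\le1\bigm|\cU\bigr)=\infty .
\]
For the flight process this quantity is finite. So the kinetic description eventually fails, however small the density.

Both results rest on one observation. When the particle is higher than ever before, no tree that it has already met can turn it down again. Two trajectories that reach such a record at nearby points can therefore be joined by $d$ new trees, and then the first is followed by the time reversal of the second. The total weight of the joined trajectories is bounded below by a square. This gives a quadratic inequality for the mean square displacement, whatever recollisions the two halves contain. In the plane, retracing paths provide infinitely many further ways of joining them.

We do not prove an invariance principle, and we obtain no lower bound on the displacement. The argument does not apply to balls, see Remark~\ref{rem:balls}. Theorem~\ref{thm:plane} also falls short of the full prediction of \cite{HC}, which is $\EE|X(t)|^2=o(t)$.

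\paragraph{Related work:}
The prediction of Hauge and Cohen was supported by the simulations of Wood and Lado \cite{WL}, and van Beijeren and Hauge \cite{BH} proposed a density-dependent exponent for the mean square displacement. The retracing mechanism in Section~\ref{sec:plane} is the one identified in \cite{HC,BH}. Randomness is essential for Theorem~\ref{thm:main}: for periodic trees in the plane, Delecroix, Hubert and Leli\`evre \cite{DHL} found displacements of order $t^{2/3}$ in almost every direction. Periodic trees of vanishing size are studied by Lutsko and Marklof \cite{LM}. For the lattice mirror model in $d\ge4$, Elboim, Gloria and Hern\'andez \cite{EGH} prove diffusivity at all times that are polynomial in the inverse density. Surveys of periodic and random Lorentz gases are given in \cite{DL,Det}.

Our method borrows three classical ideas. Splitting a path at its maximum before an exponential time comes from fluctuation theory \cite{GP}. Adding a layer to a slab to obtain a Riccati equation is the invariance method of Ambartsumian and Chandrasekhar in radiative transfer \cite{Cha}. Joining two paths and applying the Cauchy--Schwarz inequality goes back to Hammersley's work on self-avoiding polygons \cite{Ham}.

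\paragraph{Plan of paper:}
Section~\ref{sec:top} introduces the notation for trajectories at a record height. The joining estimate is proved in Subsection~\ref{ssec:join} and applied to the flux through a slab in Subsection~\ref{ssec:flux}. Section~\ref{sec:msd} contains the bound on the mean square displacement, and Section~\ref{sec:plane} treats the plane.

\section{Trajectories at a record height}\label{sec:top}

We write points as $x=(y,z)\in\R^{d-1}\times\R$ and call $z$ the height. \emph{Level $h$} is the hyperplane $z=h$. We put $Z=X_d$ and $M(t)=\max_{s\le t}Z(s)$, and we call $s$ a \emph{record time} if $Z(s')<Z(s)$ for all $s'<s$. Let $\omega_-$ consist of the trees whose bottom face lies below level $0$, and $\omega_+$ of the others. These two families are independent. In this section and the next, $c$ and $C$ are positive constants that depend only on $d$ and $\kappa$.

\begin{definition}[Lines and weights]
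A \emph{line} is a pair $\alpha=(y,u)\in\R^{d-1}\times\{-1,1\}^{d-1}$. The set of lines carries Lebesgue measure times counting measure. Suppose that $(y,0)$ is vacant.
\begin{enumerate}
\item The \emph{descending trajectory} of $\alpha$ starts at $(y,0)$ with velocity $(u,-1)$. Its first return time to level $0$ is $\sigma(\alpha)\le\infty$.
\item The \emph{ascending trajectory} of $\alpha$ starts at the same point with the opposite velocity. Its first return time to level $0$ is $\theta(\alpha)\le\infty$. If this is finite, it continues as the descending trajectory of a line $\Phi\alpha$.
\end{enumerate}
A function $F(\alpha,\omega)\ge0$ is \emph{covariant} if it is unchanged by a joint horizontal translation of $\alpha$ and $\omega$. Its intensity is
\[
\langle F\rangle=\sum_u\EE\,F\bigl((0,u),\omega\bigr).
\]
A \emph{weight} is a covariant function that depends on $\omega$ only through $\omega_-$ and vanishes when $(y,0)$ is covered.
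\end{definition}

The next lemma collects the elementary properties of the dynamics.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item\label{it:stat} Almost surely $X$ is defined for all times. The velocity and the environment seen from the particle form a stationary process. For each $t$, the paths $(X(t-s)-X(t))_{s\le t}$ and $(X(s))_{s\le t}$ have the same law.
\item\label{it:transport} The passage of trajectories from one horizontal hyperplane to another preserves Lebesgue measure. If such a passage is injective and defined in a translation covariant way, it preserves intensities.
\item\label{it:record} In the environment $\omega_-$, a particle that moves upwards at a height $z\ge0$ moves upwards forever. No tree of $\omega_-$ reaches level $r_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost surely, parallel faces lie in distinct hyperplanes and each bounded set meets finitely many faces. Between two reversals a coordinate has to travel from one such hyperplane to another, so collisions do not accumulate. The initial points that lead to an edge of a tree, or to the intersection of two faces, form a null set. Near any other point, the flow and the passage maps are compositions of translations and coordinate reflections. Hence they preserve Lebesgue measure.

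The two marginals of a random measure on pairs of points have the same intensity if its law is invariant under joint translations. This mass transport principle gives stationarity and part~\ref{it:transport}. Reversing the velocity gives the rest of part~\ref{it:stat}. Finally, only a bottom face can turn a rising particle down, and all bottom faces of $\omega_-$ lie below level $0$.
\end{proof}

By part~\ref{it:record}, the ascending trajectory of $\alpha$ in $\omega_-$ reaches level $r_d$ at time $r_d$. If it arrives at $(y,r_d)$ with velocity $(-u,1)$, we put $\Pi\alpha=(y,u)$. The map $\Pi$ is injective and preserves measure. The \emph{lift} $\hat g$ of a weight $g$ equals $g\circ\Pi^{-1}$ on the image of $\Pi$ and $0$ elsewhere. By part~\ref{it:transport}, $\langle\hat g\rangle=\langle g\rangle$.

\subsection{Joining two trajectories}\label{ssec:join}

We first describe paths that reverse the velocity and shift the position by a prescribed amount. Let $L\ge1$ and $H_L=4r_d+2L+2$. Fix $x=(y,r_d)$ and $v=(-u,1)$. For $\tau\in\R^d$ with
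\[
r_d+L\le\tau_d\le r_d+L+1,\qquad|\tau_i-\tau_d|\le L/2\quad(i<d),
\]
define the \emph{arch} $\Gamma$ by
\begin{equation}\label{eq:arch}
\Gamma_i(s)=x_i+v_i\bigl(\tau_i-|s-\tau_i|\bigr),\qquad0\le s\le2\tau_d .
\end{equation}
It returns to level $r_d$ with velocity $(u,-1)$ at the point $y'$ given by $y_i'=y_i+2v_i(\tau_i-\tau_d)$.

We say that the trees $B_1,\dots,B_d$ \emph{support} the arch if, for each $i$, the point $\Gamma(\tau_i)$ lies on the face of $B_i$ with outer normal $-v_ie_i$. The coordinate $\Gamma_i$ has a strict extremum at $\tau_i$, so the arch meets $B_i$ at no other time. Moreover $\Gamma_d(\tau_i)>2r_d$, so all $B_i$ lie above level $r_d$. The $i$-th coordinate of $B_i$ determines $\tau_i$. Given $\tau$, the other coordinates of $B_i$ range over a set of volume $\prod_{j\ne i}r_j$. Hence supporting $d$-tuples of trees have intensity
\begin{equation}\label{eq:intensity}
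\nu_1\cdots\nu_d\ud\tau=2^{1-d}\nu_1\cdots\nu_d\ud\tau_d\ud y',\qquad|y'-y|_\infty\le L .
\end{equation}
The expected number of trees that meet a given path of duration $h$ is at most $\rho|\cT|+h\sum_i\nu_i$. Since $\rho|\cT|=\nu_dr_d\le\kappa^2$, we have
\begin{equation}\label{eq:void}
\PP(\text{no tree of $\omega_+$ meets the path})\ge\exp(-\kappa^2-d\kappa h).
\end{equation}

The following lemma is the main estimate. It requires no regularity of the weight, which may be concentrated on arbitrarily small sets. We write $H=H_1$ and $Q=[0,1]^{d-1}$.

\begin{lemma}\label{lem:join}
Every weight $g$ satisfies
\begin{equation}\label{eq:join}
\bigl\langle g\cdot(g\circ\Phi)\,\one_{\{\theta\le H\}}\bigr\rangle\ \ge\ c\sum_u\EE\Bigl(\int_Q\hat g(y,u)\ud y\Bigr)^2\ \ge\ 2^{1-d}c\,\langle g\rangle^2 .
\end{equation}
\end{lemma}

\begin{proof}
Condition on $\omega_-$ and fix a line $\alpha$ with $\Pi\alpha=(y,u)$. Take an arch with $L=1$ whose endpoint satisfies $(y',u)=\Pi\alpha'$ for some line $\alpha'$. Consider the path that rises from $\alpha$ to level $r_d$ in $\omega_-$, follows the arch, and descends to $\alpha'$ in $\omega_-$. Its duration is at most $H$. Suppose that $\omega_+$ contains trees that support the arch, and that no other tree of $\omega_+$ meets this path. Then the path is the true trajectory, so $\Phi\alpha=\alpha'$ and $\theta(\alpha)\le H$.

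At most one $d$-tuple of trees of $\omega_+$ has this property, since the tuple can be read off from the trajectory. We sum over tuples with the multivariate Mecke formula \cite[Theorem~4.4]{LP}. By \eqref{eq:intensity} and \eqref{eq:void},
\[
\EE\bigl[g(\Phi\alpha)\one_{\{\theta(\alpha)\le H\}}\bigm|\omega_-\bigr]\ge c\int_{|y'-y|_\infty\le1}\hat g(y',u)\ud y' .
\]
Multiply by $g(\alpha)=\hat g(y,u)$ and take intensities. Since $\Pi$ preserves them, the left side of \eqref{eq:join} is at least
\[
c\sum_u\EE\int_Q\int_{|y'-y|_\infty\le1}\hat g(y,u)\,\hat g(y',u)\ud y'\ud y .
\]
Restricting to $y'\in Q$ gives the first inequality. The second follows from the Cauchy--Schwarz inequality and $\langle\hat g\rangle=\langle g\rangle$.
\end{proof}

\subsection{Flux through a slab}\label{ssec:flux}

For $R>0$, let $f_R(\alpha)=1$ if the descending trajectory of $\alpha$ reaches level $-R$ before time $\sigma(\alpha)$, and $f_R(\alpha)=0$ otherwise. This is a weight, and $J(R)=\langle f_R\rangle$ is the flux per unit area through a slab of thickness $R$.

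A trajectory that crosses from level $-R$ to level $h>0$ has exactly one first passage through level $0$, and there $f_R=1$. So Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:loss}
J(R)-J(R+h)=\bigl\langle f_R\,\one\{\text{the ascending trajectory does not reach level $h$ before level $-R$}\}\bigr\rangle .
\end{equation}
Next, $(M(t)-R)_+$ is the Lebesgue measure of the record times $s\le t$ with $Z(s)>R$. Reversing time at $s$ shows that
\begin{equation}\label{eq:MJ}
\EE(M(t)-R)_+\le tJ(R).
\end{equation}

\begin{corollary}\label{cor:flux}
For all $R\ge1$ and all $u$,
\begin{equation}\label{eq:flux}
J(R)\le\frac CR,\qquad\EE\Bigl(\int_Q\hat f_R(y,u)\ud y\Bigr)^2\le\frac C{R^2}.
\end{equation}
\end{corollary}

\begin{proof}
If $\theta(\alpha)\le H$ and $f_R(\Phi\alpha)=1$, the ascending trajectory reaches level $-R$ before level $H$. By \eqref{eq:loss} and Lemma~\ref{lem:join},
\begin{equation}\label{eq:riccati}
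J(R)-J(R+H)\ge c\sum_u\EE\Bigl(\int_Q\hat f_R(y,u)\ud y\Bigr)^2\ge2^{1-d}c\,J(R)^2 .
\end{equation}
Thus $1/J$ gains at least $2^{1-d}c$ over each interval of length $H$, which proves the first bound. For the second, sum the first inequality in \eqref{eq:riccati} over the thicknesses $R'=R/2+jH\le R$, $j\ge0$. There are at least $R/(2H)$ of them, each has $\hat f_{R'}\ge\hat f_R$, and the left sides add up to at most $J(R/2)\le C/R$.
\end{proof}

\section{Application to the mean square displacement}\label{sec:msd}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and assume \eqref{eq:kappa}. There is a constant $C=C(d,\kappa)$ such that
\[
\EE\max_{0\le s\le t}|X(s)|^2\le Ct\qquad\text{for all }t\ge0 .
\]
\end{theorem}

Let $\zeta$ be an independent exponential time of rate $\lambda\le1$. We compare the rise of the height to its maximum with the subsequent fall,
\[
a=M(\zeta),\qquad b=M(\zeta)-Z(\zeta).
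\]

\begin{proposition}\label{prop:ab}
We have $\EE[ab]\ge c\lambda\,(\EE a^2)^2$.
\end{proposition}

The theorem follows at once from this inequality.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By time reversal, $a$ and $b$ have the same law. Hence $\EE[ab]\le\EE a^2$, and this is finite because $a\le\zeta$. Proposition~\ref{prop:ab} now gives $\EE a^2\le C/\lambda$. For $t\ge1$ we take $\lambda=1/t$ and obtain $\EE M(t)^2\le e\,\EE a^2\le Ct$. For $t\le1$ this bound is trivial. Assumption \eqref{eq:kappa} is invariant under reflections and permutations of the coordinates. So the same bound holds for the maximum of each of the $2d$ processes $\pm X_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ab}]
Let $D_\alpha(s)$ be the depth below level $0$ of the descending trajectory of $\alpha$ at time $s$. We use the weight
\[
g(\alpha)=\int_0^{\sigma(\alpha)}e^{-\lambda s}D_\alpha(s)\ud s .
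\]
Suppose that the particle moves upwards at time $s$, and move the origin to $X(s)$. Its future is then the ascending trajectory of a line $\alpha=(0,u)$, and its past is the descending trajectory of $\alpha$. The time $s$ is a record time exactly when $s<\sigma(\alpha)$, and in that case $Z(s)=D_\alpha(s)$. Since $M$ grows at unit speed on the record times, stationarity gives
\begin{equation}\label{eq:a2}
\EE a^2=2\int_0^\infty e^{-\lambda s}\,\EE\bigl[Z(s)\one\{s\text{ is a record time}\}\bigr]\ud s=2^{1-d}\langle g\rangle .
\end{equation}

For fixed $t$, let $\mathcal S_t$ be the set of record times $s$ with the following property: the particle first returns to level $Z(s)$ at a time $s+\theta\le t$ with $\theta\le H$, and it stays below that level on $(s+\theta,t]$. For $s\in\mathcal S_t$ we have $M(t)-H\le Z(s)\le M(t)$. Hence $\mathcal S_t$ has measure at most $H$, and
\[
H\,M(t)\bigl(M(t)-Z(t)\bigr)\ge\int_{\mathcal S_t}Z(s)\bigl(Z(s)-Z(t)\bigr)\ud s .
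\]
We multiply by $\lambda e^{-\lambda t}$, take expectations and integrate over $t=s+\theta+s'$. In terms of the line $\alpha$ at time $s$, the integrand is $D_\alpha(s)D_{\Phi\alpha}(s')$. The constraints are $s<\sigma(\alpha)$, $\theta(\alpha)\le H$ and $s'<\sigma(\Phi\alpha)$. By stationarity again,
\[
H\,\EE[ab]\ge2^{-d}\lambda\,\bigl\langle g\cdot(g\circ\Phi)\,e^{-\lambda\theta}\one_{\{\theta\le H\}}\bigr\rangle .
\]
Here $e^{-\lambda\theta}\ge e^{-H}$, so Lemma~\ref{lem:join} and \eqref{eq:a2} finish the proof.
\end{proof}

\begin{remark}\label{rem:balls}
For balls, part~\ref{it:record} of Lemma~\ref{lem:basic} fails. A ball that has been hit below level $0$ may extend above it with a surface that faces downwards. To extend the proof one would have to show that a fixed proportion of the record height is gained by flights that miss all such balls. We have not been able to do this.
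\end{remark}

\section{Application to abnormal diffusion in the plane}\label{sec:plane}

In this section $d=2$, and constants may depend on all parameters of the model. Recall that $\cU$ is the event that the origin lies in an unbounded vacant component. If $\PP(\cU)=0$, almost every trajectory is bounded. We therefore assume $\PP(\cU)>0$, which holds at low density, and put
\[
G(t)=1+\int_0^t\PP\bigl(\cU,\ |X(s)|\le1\bigr)\ud s .
\]

\begin{theorem}\label{thm:plane}
Let $d=2$ and $\PP(\cU)>0$. The following two statements cannot both be true:
\begin{align}
&\lim_{\varepsilon\to0}\ \limsup_{t\to\infty}\PP\bigl(\cU,\ |Z(t)|\le\varepsilon\sqrt t\bigr)=0,\label{eq:A}\\
&\int_1^\infty\frac{\ud t}{t\,G(t)}=\infty .\label{eq:B}
\end{align}
Consequently,
\begin{equation}\label{eq:noLLT}
\limsup_{t\to\infty}\ t\,\sup_{x\in\R^2}\PP\bigl(\cU,\ |X(t)-x|\le1\bigr)=\infty .
\end{equation}
\end{theorem}

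A central limit theorem on $\cU$ with non-degenerate covariance would imply \eqref{eq:A}. A return probability of order $1/t$ would give $G(t)=O(\log t)$ and hence \eqref{eq:B}.

For $y\in\R$, let $\gamma_y$ be the trajectory in $\omega_-$ that starts at $(y,r_2)$ with velocity $(1,-1)$, stopped on its return to level $r_2$. Put
\[
E_R=\{y:\gamma_y\text{ reaches level }-R\},\qquad e_R=|E_R\cap[0,1]| .
\]
By part~\ref{it:record} of Lemma~\ref{lem:basic}, the indicator of $E_R$ is $\hat f_R(\cdot,1)$. Left-right symmetry, \eqref{eq:flux} and \eqref{eq:riccati} therefore give, for $R\ge1$,
\begin{equation}\label{eq:eR}
\EE e_R=\tfrac12J(R),\qquad\EE e_R^2\le CR^{-2},\qquad J(R)-J(R+H)\ge c\,\EE e_R^2 .
\end{equation}

We now define the retracing paths. Let $\beta=\min(r_1,r_2,1)/100$. Suppose we are given depths $1\le\ell_0<\ell_1<\cdots$ and widths $w_k\le\beta$ with $1/w_k\in\mathbb N$.

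\begin{definition}[Folds]
A point $y_0$ is a \emph{$k$-fold} if, for almost every $|\xi|<w_k$, the trajectory $\gamma_{y_0+\xi}$ reaches level $-\ell_k$, does not reach level $-\ell_{k+1}$, and ends at $(y_0-\xi,r_2)$ with velocity $(-1,1)$. A \emph{$k$-cell} is an open interval between neighbouring points of $w_k\mathbb Z$. For $j\in\mathbb Z$ we put
\begin{align*}
n_k(j)&=\#\{k\text{-folds in }[j,j+1)\},\\
N_k(j)&=1+\#\{k\text{-cells }I\subset[j,j+1]:|I\cap E_{\ell_k}|>0\}.
\end{align*}
\end{definition}

The trajectory $\gamma_{y_0+\xi}$ determines both $k$ and $y_0$. So the intervals $(y_0-w_k,y_0+w_k)$ of different folds are disjoint.

\begin{proposition}\label{prop:folds}
Assume \eqref{eq:A} and \eqref{eq:B}. Then $\ell_k$ and $w_k$ can be chosen so that almost surely there is a $j\in\mathbb Z$ with
\[
\sum_{k\ge0}\frac{n_k(j)}{N_k(0)}=\infty .
\]
\end{proposition}

We first show that this proposition implies the theorem.

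\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Assume \eqref{eq:A} and \eqref{eq:B}. For integers $L\ge2$ and $n\ge0$ put
\[
S_{L,n}=\sum_{k\le n}\ \sum_{|j|\le L-2}\frac{n_k(j)}{N_k(0)} .
\]
We claim that there is a constant $c_L>0$, independent of $n$, such that
\begin{equation}\label{eq:twoarch}
J(R)-J(R+H_L)\ge c_L\,\EE\bigl[e_R^2\,S_{L,n}\bigr]\qquad\text{for }R\ge\ell_n .
\end{equation}

Condition on $\omega_-$. Take $y\in E_R\cap[0,1]$, a $k$-fold $y_0$ counted in $S_{L,n}$, and $|\xi|<w_k$ with $y+2\xi\in E_R$. Consider an arch \eqref{eq:arch} from $y$ to $y'=y_0+\xi$, supported by two trees whose faces it touches in their middle halves. By \eqref{eq:arch}, the same two trees send the particle from $y+2\xi$ to $y_0-\xi$. By time reversal they also send it from $y_0-\xi$ to $y+2\xi$.

This gives the following path. It rises from level $0$ to $(y,r_2)$ and follows the arch to $y_0+\xi$. It runs through the fold and comes back at $y_0-\xi$. It is reflected by the two trees again, and then follows $\gamma_{y+2\xi}$ to level $-R$. The path stays below level $H_L$, and its part above level $0$ consists of two pieces of duration at most $H_L$. If no other tree of $\omega_+$ meets these pieces, it is the true trajectory and is counted in \eqref{eq:loss}.

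We apply the Mecke formula with \eqref{eq:intensity} and \eqref{eq:void}, as in Lemma~\ref{lem:join}. Since the intervals of the folds are disjoint, this yields
\[
J(R)-J(R+H_L)\ge2c_L\,\EE\sum_{k\le n}\ \sum_{|j|\le L-2}n_k(j)\int_0^1\!\!\int_{-w_k}^{w_k}\one_{E_R}(y)\,\one_{E_R}(y+2\xi)\ud\xi\ud y .
\]
The double integral is at least $\frac12\sum_I|I\cap E_R|^2$, where $I$ runs over the $k$-cells in $[0,1]$. As $E_R\subset E_{\ell_k}$, fewer than $N_k(0)$ terms are non-zero. By the Cauchy--Schwarz inequality the double integral is at least $e_R^2/(2N_k(0))$. This proves \eqref{eq:twoarch}.

Now let $A\ge1$. By Proposition~\ref{prop:folds} we can choose $L$ with $\PP(\sup_nS_{L,n}<\infty)<1/(4A)$. We then choose $n$ so that the event $\mathcal B=\{S_{L,n}<AH_L/c_L\}$ has probability at most $1/(4A)$. Let $R\ge\ell_n$. If $\EE e_R^2\ge A(\EE e_R)^2$, then \eqref{eq:eR} gives
\[
J(R)-J(R+H)\ge cA\,J(R)^2 .
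\]
Otherwise $\EE[e_R\one_{\mathcal B}]\le\frac12\EE e_R$ by the Cauchy--Schwarz inequality. Then $\EE[e_R^2\one_{\mathcal B^c}]\ge J(R)^2/16$, and \eqref{eq:twoarch} gives
\[
J(R)-J(R+H_L)\ge AH_L\,J(R)^2/16 .
\]
In both cases $1/J$ gains at least $cA$ times the length of the step, with $c$ independent of $A$. Since $A$ is arbitrary,
\[
\lim_{R\to\infty}R\,J(R)=0 .
\]
Taking $R=\varepsilon\sqrt t$ in \eqref{eq:MJ}, we find $\PP(M(t)\ge2\varepsilon\sqrt t)\le\varepsilon^{-2}RJ(R)\to0$. By symmetry, $Z(t)/\sqrt t\to0$ in probability. This contradicts \eqref{eq:A}.

Finally, suppose that the quantity in \eqref{eq:noLLT} is finite. Then $G(t)=O(\log t)$, so \eqref{eq:B} holds. We cover the rectangle $\{|y|\le A\sqrt t,\ |z|\le\varepsilon\sqrt t\}$ by unit discs and use Theorem~\ref{thm:main} for $|X_1(t)|>A\sqrt t$. This bounds the upper limit in \eqref{eq:A} by $CA\varepsilon+CA^{-2}$ for every $A$. So \eqref{eq:A} holds as well, which is impossible.
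\end{proof}

It remains to prove Proposition~\ref{prop:folds}. We create folds by adding a tree at a place where it changes nothing but the depth of a dead end.

\begin{definition}[Wells]
An \emph{upward well} is a vacant rectangle $W=(p,p+m)\times(h,h+10\beta)$ with $\beta\le m\le2\beta$ such that the rest of
\[
[p-r_1,p+m+r_1]\times[h-r_2,h+10\beta)
\]
is covered by trees. Its \emph{mouth} is its top side. A \emph{downward well} is defined by reflecting this in a horizontal line. A \emph{well} is a well of either kind.
\end{definition}

A well is determined by one of its concave corners, so wells have finite intensity. Wells of the same kind are disjoint, and each visit to a well lasts exactly $20\beta$.

Wells in unbounded vacant components have positive intensity. Indeed, three trees can form the walls and the floor. Finitely many more cover the rest of the required set while leaving the channel above the mouth free, and this arrangement is stable under small displacements. Take a large square centred at the origin. With probability at least $\PP(\cU)$, it lies in an unbounded vacant component once the trees that meet it are removed. Independently, with positive probability, those trees form exactly such an arrangement in its interior.

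We call the corners of the vacant set of $\omega_-$ and the endpoints of its mouths \emph{special points}. Let $\mathcal D_R$ be the set of $y$ for which $\gamma_y$ meets a special point before it reaches level $-R$.

\begin{lemma}\label{lem:parallel}
For $R\ge1$ the set $\mathcal D_R$ has intensity at most $CR$. On an interval that is disjoint from $\mathcal D_R$, the trajectories $\gamma_y$ move in parallel until they stop or reach level $-R$. That is, they have the same height at all times and enter the same wells at the same times.
\end{lemma}

\begin{proof}
The special points above level $-R$ have intensity at most $CR$ per unit of horizontal length. From each of them at most four trajectories can be traced backwards, and each of these gives at most one point of $\mathcal D_R$. The first claim follows by mass transport. The faces and mouths met by $\gamma_y$ can change, as $y$ varies, only when $\gamma_y$ meets a special point. The height is determined by the sequence of horizontal faces that are hit. This gives the second claim.
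\end{proof}

Given $\ell$, $K\ge4$ and $w$, we call $y$ \emph{regular} if its distance from $\mathcal D_{K\ell}$ exceeds $w$. For regular $y$, let $V(y)$ be the number of distinct wells with mouth at a height in $[-3\ell,-2\ell]$ that $\gamma_y$ enters before it reaches level $-K\ell$. For other $y$ we put $V(y)=0$.

\begin{lemma}\label{lem:visits}
Assume \eqref{eq:A}. There are constants $K\ge4$ and $K',K''\ge1$ with the following property. Let $\ell$ be large, $t=K'\ell^2$ and $w=1/\lceil K''\ell^2\rceil$. Then there is a random variable $Y\ge0$ with
\[
\int_0^1V(y)\ud y\ge\frac{cY}{G(t)},\qquad\EE Y\ge c\ell,\qquad\EE Y^2\le C\ell^2 .
\]
\end{lemma}

\begin{proof}
An \emph{exit} is a point on the mouth of a well in an unbounded vacant component, together with one of the two outgoing velocities. For a property $\mathcal A$ of the trajectory that starts from an exit, let $\QQ(\mathcal A)$ be the expected length, per unit area, of the set of exits with this property. The total mass $q$ of $\QQ$ is positive and finite, and $\QQ$ is invariant under both coordinate reflections. Flowing the exits backwards for time $\beta$ shows that
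\begin{equation}\label{eq:QP}
\QQ(\mathcal A)\le C\,\PP\bigl(\cU,\ X\text{ passes an exit with property $\mathcal A$ during }[0,\beta]\bigr).
\end{equation}

We measure heights from the exit. By \eqref{eq:A} and \eqref{eq:QP} we can choose $K'$ so that $\QQ(|Z(t)|<3\ell)\le q/2$ for large $\ell$. By symmetry, $\QQ(Z(t)\ge3\ell)\ge q/4$. By Theorem~\ref{thm:main} and \eqref{eq:QP}, for large $K$,
\[
\QQ\Bigl(\max_{s\le t}|Z(s)|\ge(K-3)\ell\Bigr)\le q/16 .
\]
In the situation of \eqref{eq:QP}, each return to the same well keeps the particle within distance $1$ of the origin for a time $20\beta$. So by Markov's inequality, after increasing $K$,
\[
\QQ\bigl(\text{more than $KG(t)$ returns to the same well before time $t$}\bigr)\le q/16 .
\]
Call an exit \emph{good} if $Z(t)\ge3\ell$ and neither of the last two events occurs. Good exits have mass at least $q/8$.

From a good exit at a height in $[-3\ell,-2\ell]$, the particle reaches level $0$ by time $t$ without touching level $-K\ell$. Until then it sees only $\omega_-$, and we continue it in $\omega_-$ to level $r_2$. By left-right symmetry, half of this flux arrives with velocity $(-1,1)$.

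We now reverse time. Let $V'(y)$ count the entrances of $\gamma_y$ into wells with mouth at a height in $[-3\ell,-2\ell]$ that satisfy three conditions. They occur by time $t+r_2$, they occur before $\gamma_y$ reaches level $-K\ell$, and they are preceded by at most $KG(t)$ entrances into the same well. Conservation of flux gives
\[
\EE\int_0^1V'(y)\ud y\ge q\ell/16 .
\]
Moreover $V'\le Ct\,\one_{E_\ell}$, and $V'(y)\le(KG(t)+1)V(y)$ for regular $y$.

Let $Y$ be the integral of $V'$ over the regular points of $[0,1]$. This gives the first inequality. By Lemma~\ref{lem:parallel}, the irregular points of $[0,1]$ have expected measure at most $CK\ell w$. Hence $\EE Y\ge q\ell/16-CtK\ell w$, which is at least $q\ell/32$ if $K''$ is large. Finally $Y\le Ct\,e_\ell$, so $\EE Y^2\le C\ell^2$ by \eqref{eq:eR}.
\end{proof}

From now on we take $\ell_k=\ell_0K^k$ with $\ell_0$ large. We write $t_k,w_k,V_k,Y_k$ for the objects of Lemma~\ref{lem:visits} at $\ell=\ell_k$. Let $\cF_k$ be generated by the trees of $\omega_-$ that meet $\{z\ge-\ell_k\}$. Then $N_k(j)$ is $\cF_k$-measurable and $n_k(j)$ is $\cF_{k+1}$-measurable.

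\begin{lemma}\label{lem:piston}
We have $\EE[n_k(0)\mid\cF_k]\ge c\,\EE\bigl[\int_0^1V_k(y)\ud y\bigm|\cF_k\bigr]$.
\end{lemma}

\begin{proof}
Let $W$ be a well as in the definition of $V_k$, with width $m$. We treat an upward well; the other case is its mirror image. Add a tree $B$ whose horizontal range contains $[p,p+m]$ and whose top lies at a distance $D\in[5\beta,5\beta+2m)$ below the mouth. The positions of $B$ have measure $(r_1-m)\ud D$. By the definition of a well, $B$ changes the vacant set only by raising the floor of $W$. Also, $B$ does not meet $\{z\ge-\ell_k\}$.

To a particle in $W$ with horizontal position $p+x$ and horizontal velocity $u$ we assign the phase $\phi=ux$ modulo $2m$. The phase grows at unit speed, and reversing the velocity changes its sign. A particle that enters with phase $-D+\xi$ therefore leaves with phase $D+\xi$. It then retraces the trajectory that entered with phase $-D-\xi$.

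Suppose that $y$ is regular and that $\gamma_y$ first enters $W$ with phase $-D$, before reaching level $-\ell_{k+1}$. By Lemma~\ref{lem:parallel}, for $|\xi|<w_k$ the trajectory $\gamma_{y+\xi}$ first enters $W$ with phase $-D\pm\xi$, where the sign does not depend on $\xi$. Adding $B$ does not affect it up to that moment. Afterwards it retraces $\gamma_{y-\xi}$. Hence $y$ is a $k$-fold of the new configuration.

The map from $y$ to the phase of the first entrance into $W$ is injective and preserves measure. As $D$ varies, $-D$ runs once through all phases. Summing over $W$, we see that the positions of $B$ that create a $k$-fold in $[0,1)$ in this way have measure at least
\[
\frac{r_1}2\int_0^1V_k(y)\ud y .
\]
In the new configuration the fold determines $B$, because $B$ carries the horizontal face that is hit at the middle of the excursion. The claim follows from the Mecke formula for the trees that do not meet $\{z\ge-\ell_k\}$. These form a Poisson process independent of $\cF_k$.
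\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:folds}]
A $k$-cell that meets $E_{\ell_k}$ in positive measure either lies in $E_{\ell_k}$ or contains a point of $\mathcal D_{\ell_k}$. By Lemma~\ref{lem:parallel}, \eqref{eq:flux} and \eqref{eq:eR},
\[
\EE N_k(0)\le1+w_k^{-1}\EE e_{\ell_k}+C\ell_k\le C\ell_k .
\]
Put
\[
N_k^*=\sum_{j\in\mathbb Z}2^{-|j|}N_k(j),\qquad\eta_k=\frac{n_k(0)}{N_k^*} .
\]
Then $\EE N_k^*\le C\ell_k$. The interval of each $k$-fold contains a $k$-cell that lies in $E_{\ell_k}$ up to a null set, and different folds give different cells. Hence $0\le\eta_k\le2$.

By Lemma~\ref{lem:visits} and the Paley--Zygmund inequality, $\EE[Y_k\mid\cF_k]\ge c\ell_k$ with probability at least $c$. We combine this with Lemma~\ref{lem:piston} and Markov's inequality for $N_k^*$. It follows that there is a $\delta>0$ such that each of the events
\[
\mathcal A_k=\bigl\{\EE[\eta_k\mid\cF_k]\ge\delta/G(t_k)\bigr\}
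\]
has probability at least $\delta$.

The times $t_k$ grow geometrically and $G$ is increasing, so \eqref{eq:B} gives $\sum_k1/G(t_k)=\infty$. Therefore $\sum_k\one_{\mathcal A_k}/G(t_k)$ diverges with positive probability. Otherwise it would be bounded on an event of probability at least $1-\delta/2$, although its integral over that event is at least $\frac\delta2\sum_k1/G(t_k)$.

The partial sums of $\eta_k-\EE[\eta_k\mid\cF_k]$ form a martingale with bounded increments. Almost surely such a martingale either converges or oscillates \cite[Theorem~4.3.1]{Dur}, so it cannot tend to $-\infty$. Hence $\sum_k\eta_k=\infty$ with positive probability.

The Poisson process $\omega_-$ is ergodic under horizontal shifts by integers. So almost surely there is a $j$ for which
\[
\sum_k\frac{n_k(j)}{\sum_i2^{-|i|}N_k(j+i)}=\infty .
\]
The denominator is at least $2^{-|j|}N_k(0)$, and the proposition follows.
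\end{proof}

This completes the proof of Theorem~\ref{thm:plane}.

\end{document}
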